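\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\DF}[1]{{\bf #1\/}}
\newcommand{\ems}{\varnothing}
\newcommand{\sm}{\setminus}
\newcommand{\lcn}{\chi_{\ell}}
\newcommand{\f}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{{\cal F}}
\newcommand{\cK}{{\cal K}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf The Exact Kostochka--Yancey Bound for List-Critical Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A simple graph is $(k+1,\lcn)$-critical if its choice number is $k+1$ and drops whenever a vertex is deleted. In 2014 Kostochka and Yancey found the best linear lower bound for the number of edges of graphs that are critical for the chromatic number. For $(k+1,\lcn)$-critical graphs with large $k$, the best lower bound for the average degree in the literature is $k+\frac1{24}$. We prove that, for every sufficiently large $k$, the bound of Kostochka and Yancey holds for list coloring without any loss: a $(k+1,\lcn)$-critical graph with $n$ vertices and $m$ edges satisfies $2m\geq (k+1-\frac2k)(n-1)+2$, with equality exactly for the Ore graphs. We also determine the minimum number of edges for all $n\geq 2k$ with $n\equiv 0,1,2\pmod k$. The main step shows that a $k$-colorable graph with maximum average degree at most $k+1-\frac2k$ is $k$-choosable.
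\end{abstract}

\section{Introduction and main results}

Graphs are finite and loopless, and they may have parallel edges unless they are called \DF{simple}. We write $d(v)$ for the degree of a vertex $v$ and $N(v)$ for its neighborhood. For disjoint vertex sets $S$ and $R$, let $e(S)$ be the number of edges inside $S$, and let $e(S,R)$ be the number of edges between $S$ and $R$. A \DF{clique} is a set of pairwise adjacent vertices. A graph $G$ is \DF{$k$-choosable} if it can be properly colored from any lists of size $k$, and the least such $k$ is its \DF{choice number} $\lcn(G)$. A simple graph $G$ is \DF{$(k+1,\lcn)$-critical} if $\lcn(G-v)<\lcn(G)=k+1$ for every vertex $v$. With the chromatic number $\chi$ in place of $\lcn$ we obtain the \DF{$(k+1,\chi)$-critical} graphs. Let $f^\ell_k(n)$ and $f_k(n)$, respectively, be the least number of edges of such a graph on $n$ vertices. Throughout the paper,
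$$\alpha=k+1-\frac2k.$$

The first lower bounds for $f_k(n)$ are due to Dirac \cite{Dirac} in 1957 and to Gallai \cite{Gallai} in 1963. The sparsest critical graphs arise as follows. To form an \DF{Ore composition} of two disjoint graphs, delete an edge $xy$ of the first, split a vertex of the second into two non-isolated vertices, and identify these with $x$ and $y$. A \DF{$(k+1)$-Ore graph} is a graph built from copies of $K_{k+1}$ by Ore compositions. Kostochka and Yancey proved the following inequality in 2014 \cite{KY14} and settled the case of equality in 2018 \cite{KY18}.

\begin{theorem}[Kostochka and Yancey]\label{thm:KY}
If $k\geq3$ and $G$ is a $(k+1,\chi)$-critical graph of order $n$, then $2|E(G)|\geq\alpha(n-1)+2$. Equality holds if and only if $G$ is a $(k+1)$-Ore graph.
\end{theorem}

Their proof colors a subgraph, contracts its color classes and later permutes the colors. This is impossible for lists, and the bounds for $f_k^\ell(n)$ have remained much weaker. Kostochka and Stiebitz \cite{KS03}, Kierstead and Rabern \cite{KR}, Cranston and Rabern \cite{CR}, Rabern \cite{Rabern}, and Bradshaw, Choi, Kostochka, and Xu \cite{BCKX,BCKX2} obtained lower bounds of the form $k+O(1/k)$ for the average degree of a non-complete $(k+1,\lcn)$-critical graph. In 2026 Bradshaw \cite{Bradshaw} reached $k+\frac1{24}$ for large $k$. He considered it likely that the true value is $k+1-o(1)$ as $k\to\infty$. In 2019 Kostochka, Schweser, and Stiebitz \cite{KSS} had posed the sharper problem whether $f_k^\ell(n)\geq f_k(n)$.

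Our main result says that, for large $k$, lists create no new obstruction up to the density in Theorem~\ref{thm:KY}.

\begin{theorem}\label{thm:main}
There is an integer $k_0$ such that the following holds for all $k\geq k_0$. If $G$ is a simple graph with $\chi(G)\leq k$, and $2e(S)<\alpha|S|+2$ for all $S\subseteq V(G)$, then $G$ is $k$-choosable.
\end{theorem}

Hence Theorem~\ref{thm:KY} carries over to list coloring with the same slope, the same additive term and the same extremal graphs.

\begin{theorem}\label{thm:critical}
If $k\geq k_0$ and $G$ is a $(k+1,\lcn)$-critical graph of order $n$, then $G$ is $(k+1,\chi)$-critical or $2|E(G)|\geq\alpha n+2$. In particular,
$$2|E(G)|\geq\Big(k+1-\frac2k\Big)(n-1)+2,$$
and equality holds if and only if $G$ is a $(k+1)$-Ore graph.
\end{theorem}

\begin{corollary}\label{cor:values}
Let $k\geq k_0$. If $n\geq2k$ and $n\equiv0,1$ or $2\pmod k$, then $f_k^\ell(n)=f_k(n)$. Moreover,
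$$\liminf_{n\to\infty}\frac{2f_k^\ell(n)}n=k+1-\frac2k .$$
\end{corollary}

These results are derived in Section~\ref{sec:critical} from Theorem~\ref{thm:potential}, which concerns a class of covers lying between list assignments and the DP-covers of Dvo\v r\'ak and Postle \cite{DP}. Some restriction on the covers is needed, because Theorem~\ref{thm:critical} is false for DP-coloring (see Section~\ref{sec:remarks}). We make no attempt to compute $k_0$.

The proof uses several known ideas. Potentials, the cloning of low vertices and clusters come from Kostochka and Yancey \cite{KY14}. Potentials for covers with parallel edges and variable list sizes were used in \cite{BCKX,Bradshaw}. Treating sparse neighborhoods and large cliques separately goes back to Reed \cite{Reed}; see \cite{CKR,DKM} for lists and covers. Comparing the list sizes of neighbors, and discharging in order to isolate a colorable subgraph, are ideas of Kelly and Postle \cite{KP20,KP23}. Saving colors only at a sparse set of vertices that are colored last appears in the work of Bernshteyn and Lee \cite{BL}. The main new ingredients are labeled covers, the reduction in Claim~\ref{cl:twins}, and the exact accounting in Section~\ref{sec:clusters}.

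\section{Labeled covers and potentials}

We fix the constants
$$\theta=1-\frac1k,\qquad \beta=\frac1{20},\qquad \lambda=10^{12},\qquad C=10^{20},\qquad \eta=\frac Ck,$$
and assume that $k$ is sufficiently large. The constants hidden in asymptotic notation are absolute.

A \DF{configuration} consists of a graph $G$ with $\chi(G)\leq k$, pairwise disjoint sets $X_v$ $(v\in V(G))$ of at most $k$ \DF{colors} each, a \DF{label} for every color, and a matching $M_e$ between $X_u$ and $X_v$ for every edge $e$ with ends $u,v$. We require the following.
\begin{description}
\item[(L1)] The two colors of any pair in $M_e$ have the same label.
\item[(L2)] Different pairs in $M_e$ have different labels.
\end{description}
A label may be repeated within a set $X_v$. We denote the configuration by $G$ as well, and every subgraph inherits a configuration. A \DF{coloring} selects a color from each $X_v$ so that no pair of any $M_e$ is selected. Colorings in the ordinary sense will always be called \DF{proper $k$-colorings}. A configuration is \DF{critical} if it is uncolorable but all its proper subgraphs are colorable.

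Put $h(v)=|X_v|$, $\delta(v)=k-h(v)$ and $s(v)=d(v)-h(v)$. A vertex $v$ is \DF{full} if $h(v)=k$, and it is \DF{special} if $2\leq h(v)\leq k/2$ and $d(v)\leq h(v)$. Define
$$w_0(0)=-2,\qquad w_0(h)=(h-1)(1+1/k)\quad(1\leq h\leq k-1),\qquad w_0(k)=\alpha .$$
The first and the last increment of $w_0$ equal $2$, and all others equal $2-\theta$. The \DF{weight} $w(v)$ is $w_0(h(v))+\beta$ if $v$ is special, and $w_0(h(v))$ otherwise. The \DF{potential} of a vertex set $S$ is
$$\rho(S)=\sum_{v\in S}w(v)-2e(S).$$
Weights do not decrease when we pass to a subgraph.

\begin{theorem}\label{thm:potential}
If $k$ is sufficiently large, then every critical configuration $G$ satisfies $\rho(V(G))\leq-2$.
\end{theorem}

Theorem~\ref{thm:KY} enters the proof through the following variant of an argument from \cite{KY14}.

\begin{proposition}\label{prop:extension}
Let $F$ be a graph, let $R\subseteq V(F)$ satisfy $\chi(F-R)\leq k$, and let $u\in V(F)\sm R$. Let $\psi$ be a proper $k$-coloring of $F[R]$, and let $A$ be a set of at most $k/3$ of the $k$ colors. If $\psi$ does not extend to a proper $k$-coloring of $F$ in which $u$ avoids $A$, then there is a non-empty set $S\subseteq V(F)\sm R$ with $\alpha|S|\leq2e(S)+2e(S,R)$.
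\end{proposition}
\begin{proof}
Replace $R$ by a clique whose vertices are the $k$ colors, redirect the edges leaving $R$ according to $\psi$, and join $u$ to $A$. The new graph has no proper $k$-coloring, so it contains a $(k+1,\chi)$-critical graph. This subgraph consists of a non-empty set $S$ outside the clique and $q\geq1$ vertices of the clique, and it uses $i\leq\min\{q,k/3\}$ of the edges added at $u$. By Theorem~\ref{thm:KY},
$$\alpha|S|-2e(S)-2e(S,R)\leq\alpha-2+2i-\big(\alpha q-q(q-1)\big).$$
The right side is at most $0$ for $q=1$. The same holds for $2\leq q\leq k$, since then $\alpha q-q(q-1)\geq2k-2$.
\end{proof}

The proof of Theorem~\ref{thm:potential} consists of a sequence of claims and ends in Section~\ref{sec:coloring}. Compare configurations lexicographically by the triple
$$\Big(|V(G)|,\ \ |E(G)|+\sum_v\delta(v),\ \ -\sum_vd(v)^2\Big),$$
and let $G$ be a smallest counterexample, with vertex set $V$. So $\rho(V)>-2$, and $h(v)\geq1$ and $s(v)\geq0$ for all $v$. We call $v$ \DF{low} if $s(v)=0$ and \DF{high} otherwise. Every smaller uncolorable configuration has a critical subgraph, and this subgraph has potential at most $-2$.

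For each pair of adjacent vertices we fix one \DF{main edge} joining them. If $K$ is a clique and $v\in K$, then the \DF{extra edges} at $v$ are the edges at $v$ other than the main edges to $K\sm\{v\}$. If $|K|=k+1-j$, then $j\geq1$, and there are $j+s(v)-\delta(v)$ extra edges at $v$.

Suppose that some vertices are colored. A color of an uncolored vertex $z$ is \DF{killed} along an edge $e$ if $M_e$ matches it to the color of the other end of $e$. It is \DF{available} if it is not killed. We say that $z$ has $i$ \DF{savings} if the number of edges from $z$ to colored vertices exceeds the number of killed colors by at least $i$. If, in addition, $m$ edges join $z$ to uncolored vertices, then $z$ has at least $m-s(z)+i$ available colors. Savings persist when the coloring is extended. Coloring greedily, with the low vertices last, we obtain the following.
\begin{description}
\item[(G)] Let $K$ be an uncolored clique with $t$ low vertices, one of which has a saving. If $s(v)<t$ for all $v\in K$, then the coloring extends to $K$.
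\end{description}

We need two constructions. First, let $u$ and $y$ be distinct neighbors of $z$. Pad $X_u,X_y,X_z$ to size $k$ with dummy colors, which count as unavailable, and extend the matchings of the main edges $uz$ and $yz$ to perfect matchings. A color of $u$ and a color of $y$ are \DF{tied at $z$} if they are now matched to the same color of $z$. This is a bijection, and giving $u$ and $y$ tied colors yields a saving for $z$.

Second, let $e=ux$ and $e'=u'y$ be edges with $u\neq u'$. Their \DF{bypass} is a new edge $uu'$. Its matching consists of all equally labeled pairs formed by a color of $u$ matched in $M_e$ and a color of $u'$ matched in $M_{e'}$. It satisfies (L1) and (L2).

\begin{claim}\label{cl:basic}
The following statements hold, where $T$ is a clique of $t\geq2$ low vertices.
\begin{itemize}
\item[\rm(a)] If $u$ and $v$ are joined by $\mu>\max\{s(u),s(v)\}$ edges, then $(\mu-s(u))(\mu-s(v))\leq\mu$. In particular, no parallel edges join two low vertices.
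\item[\rm(b)] In every coloring of $G-T$, no vertex of $T$ has a saving, and the available colors of any two vertices of $T$ are perfectly matched.
\item[\rm(c)] If $u$ and $v$ are non-adjacent and each is joined to every vertex of $T$ by exactly one edge, then $s(u)+s(v)\geq t-1$.
\end{itemize}
\end{claim}
\begin{proof}
For (a), color $G-\{u,v\}$. Every available color of $u$ is matched to every available color of $v$. So all these colors have one label, and by (L2) each edge accounts for at most one pair.

The first part of (b) follows from (G). If an available color of $x\in T$ were not matched to an available color of $y\in T$, then using it would give $y$ a saving, and (G) would apply to $T\sm\{x\}$.

If (c) fails, color $G-(T\cup\{u,v\})$ and fix $x\in T$. Both $u$ and $v$ have available colors, at least $t+2$ in total. Unless $x$ already has a saving, it has $t+1$ available colors. So we can color $u$ and $v$ in such a way that $x$ has a saving, contrary to (b).
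\end{proof}

\begin{claim}\label{cl:gap}
Let $\ems\neq R\subsetneq V$. Let $T\subseteq V\sm R$ be a set of non-special vertices, of which $m$ are full, and let $i_x$ be integers with $0\leq i_x\leq\min\{e(x,R),h(x)-1\}$ for $x\in T$. Then
$$\rho(V)\leq\rho(R)-2-\theta\sum_{x\in T}i_x+\theta m .$$
In particular, $\rho(R)>0$.
\end{claim}
\begin{proof}
Color $G[R]$ and keep only the available colors on $G-R$. The weights $w'$ in this \DF{residual configuration} satisfy
\begin{equation}\label{eq:residual}
w(v)-w'(v)\leq2e(v,R).
\end{equation}
Indeed, the increments of $w_0$ are at most $2$. A special vertex stays special unless at most one color remains, and in that case the increment $w_0(2)-w_0(1)<2-\beta$ is involved. For $x\in T$, inequality \eqref{eq:residual} has slack at least $\theta i_x$ if $x$ is not full, and at least $\theta(i_x-1)$ if $x$ is full.

The residual configuration is smaller and uncolorable, so some non-empty set $S$ has potential at most $-2$ in it. Hence $\rho(R\cup S)$ is at most $\rho(R)-2$ minus the total slack on $S$. Repeat the argument with $R\cup S$ until $V$ is reached.
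\end{proof}

\begin{claim}\label{cl:force}
Let $K,R\subseteq V$ be disjoint with $|K|\geq2$, let $v\in K$, and let $\f$ be a coloring of $G-K$. Let $F$ be a set of edges from $v$ to $V\sm(K\cup R)$, and let $D\subseteq X_v$ have size $q$ with $1\leq q\leq k/2$. Suppose that every coloring of $G-K$ that agrees with $\f$ on $R$ kills each color of $D$ along an edge of $F$. Then there are an integer $i\geq q$ and a set $R'$ with $R\subseteq R'\subseteq V\sm K$ such that at least $i$ edges of $F$ end in $R'$ and
$$\rho(R')\leq\rho(R)+2i-2-w_0(q).$$
If $i=q\geq2$, then the right side can be lowered by $\beta$.
\end{claim}
\begin{proof}
Color $R$ by $\f$, take the residual configuration on $G-(K\cup R)$, and add $v$ with the colors $D$ and the edges $F$. The result is smaller and uncolorable. A critical subgraph $H$ contains $v$, since $\f$ colors the rest. Let $i\geq q$ be the degree of $v$ in $H$, and put $R'=R\cup (V(H)\sm\{v\})$. The bound follows from \eqref{eq:residual}. If $i=q\geq2$, then $v$ is special in $H$.
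\end{proof}

\section{Low vertices in large cliques}

The next claim is the reason for the additional weight of special vertices.

\begin{claim}\label{cl:twins}
Let $K$ be a clique of size $k+1-j$, let $T$ be the set of its low vertices, and let $t=|T|$. Suppose that $T$ contains a full vertex, $t\geq\lambda j$, and $s(v)\leq t/5$ for all $v\in K$. Then the vertices of $T$ are full, are incident with no parallel edges, and have the same closed neighborhood.
\end{claim}
\begin{proof}
We first prove the following for every coloring of $G-T$ and all distinct $x,y\in T$.
\begin{description}
\item[$(*)$] Each color $\xi$ of $x$ that is not killed along an extra edge is matched to a color of $y$ that is not killed along an extra edge.
\end{description}
If $\xi$ is available, this is Claim~\ref{cl:basic}(b). Otherwise $\xi$ is killed along a main edge $vx$ with $v\in K\sm T$. Since $x$ and $y$ have no savings, the main edge $vy$ kills a color $\xi'$ with the same label, and no other edge kills $\xi$ or $\xi'$. There are at least $4t/5>2(j+1)$ ways to recolor $v$, and one of them makes both $\xi$ and $\xi'$ available. By Claim~\ref{cl:basic}(b) and (L2), these two colors are matched. This proves $(*)$.

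For $R\subseteq V\sm T$ and $x\in T$, let $e_x(R)$ be the number of extra edges from $x$ to $R$. Put
$$a(R)=\max_{x\in T}\big(\delta(x)+e_x(R)\big)\leq j\quad\mbox{and}\quad\Phi(R)=\rho(R)-\theta\sum_{x\in T}e_x(R)-2a(R).$$
Let $\pi(0)=0$, $\pi(1)=\theta$, and $\pi(i)=\theta+\beta$ for $i\geq2$. Then $\pi$ is subadditive and $\pi(i)\leq\theta i$.

Suppose that $q=a(R)-\delta(x)-e_x(R)>0$ for some $x\in T$, and let $y$ attain the maximum $a(R)$. Fix a coloring of $G-T$. The extra edges into $R$ leave $k-a(R)$ colors at $y$ and $q$ more at $x$. So $q$ of the colors left at $x$ are matched to none of those left at $y$. By $(*)$, Claim~\ref{cl:force} applies to these $q$ colors and the other extra edges at $x$. It gives $i$ and $R'$ with $i'=e_x(R')-e_x(R)\geq i\geq q$ and $a(R')\geq a(R)+i-q$. Therefore $\rho-\theta e_x-2a$ decreases by at least $\theta(i'-q+1)$, and by a further $\beta$ if $i=q\geq2$. This decrease is at least $\pi(i')$. Consequently,
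$$\Phi(R')\leq\Phi(R)-\sum_{z\in T}\pi\big(e_z(R')-e_z(R)\big).$$

Starting from any $R_0\subseteq V\sm T$, we repeat this step until we reach a set $R$ with $\delta(x)+e_x(R)=a(R)$ for all $x\in T$. Let $m$ be the number of full vertices in $T$. If $a(R_0)\geq1$, then $R\neq\ems$, and Claim~\ref{cl:gap} gives
\begin{equation}\label{eq:process}
0<\rho(V)+2\leq\rho(R_0)+2\big(a(R)-a(R_0)\big)-\sum_{x\in T}\pi(e_x(R))+\theta m .
\end{equation}

Suppose that some vertex of $T$ is not full, and take $R_0=\ems$. Every full $x\in T$ has $e_x(R)=a(R)\geq a(R_0)\geq1$. So the right side of \eqref{eq:process} is at most $0$ if $a(R)=a(R_0)$, and at most $2j-\beta t<0$ otherwise. Hence all vertices of $T$ are full. Since $\beta t>4j$, inequality \eqref{eq:process} now shows that
\begin{equation}\label{eq:nosmall}
\rho(R_0)>2j\quad\mbox{whenever } R_0\subseteq V\sm T\mbox{ and }a(R_0)\geq2 .
\end{equation}

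If a color of $x\in T$ were unmatched on the edge to some $y\in T$, then $(*)$ and Claim~\ref{cl:force} with $R=\ems$ would give a set $R'$ with $e_x(R')\geq i\geq1$ and $\rho(R')\leq2i-2$. This contradicts Claim~\ref{cl:gap} if $i=1$, and \eqref{eq:nosmall} otherwise. So the sets $X_x$ with $x\in T$ carry the same $k$ distinct labels. By Claim~\ref{cl:basic}(b), no parallel edges meet $T$. Let $N_x=N(x)\sm K$, a set of $j$ vertices. By $(*)$, every coloring of $G-T$ uses the same set of labels on each $N_x$.

Suppose that the sets $N_x$ are not all equal. Given $x,y\in T$ and $u\in N_y\sm N_x$, add to $G-T$ the bypass of $uy$ and $u'x$ for every $u'\in N_x$. The result has no coloring. If it has a proper $k$-coloring, then it is a smaller configuration, and a critical subgraph uses $i\geq1$ new edges. Only $u$ can have a larger degree there than in $G$, and only if $i\geq2$. So the vertex set $R$ of this subgraph has $e_x(R)\geq i$, and $\rho(R)\leq0$ if $i=1$, while $\rho(R)\leq2i-2+\beta$ if $i\geq2$. Both are impossible. Thus
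\begin{equation}\label{eq:virtual}
\psi(N_x)=\psi(N_y)\quad\mbox{for all $x,y\in T$ and all proper $k$-colorings $\psi$ of $G-T$.}
\end{equation}
In particular, a vertex lying in some but not all of the sets $N_x$ has degree greater than $k/2$, since otherwise we could recolor it to violate \eqref{eq:virtual}. So it is not special.

Let $G_x$ arise from $G$ by replacing every vertex of $T$ with a copy of $x$, where two copies are joined by the identity matching. It is uncolorable by Claim~\ref{cl:basic}(b), and $\chi(G_x)\leq k$ by \eqref{eq:virtual}. No weight has decreased. The degree vector of $G$ is the average of the degree vectors of the graphs $G_x$, and these are not all equal. By strict convexity, some $G_x$ is smaller than $G$. A critical subgraph of this $G_x$ meets $T$, and hence contains $T\cup N(x)$. So there is a set $R$ with $N(x)\sm T\subseteq R\subseteq V\sm T$ and
\begin{equation}\label{eq:clone}
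\rho(R)+\alpha t-t(t-1)-2t(k+1-t)\leq-2 .
\end{equation}
Choose such an $R$ maximal. If some $u\in N_y$ lies outside $R$, apply Proposition~\ref{prop:extension} to $G-T$, with the restriction to $R$ of a proper $k$-coloring $\psi$ of $G-T$ and with $A=\psi(N_x)$. By \eqref{eq:virtual}, it enlarges $R$ without increasing the potential. Hence $R$ contains every $N_y$. Then \eqref{eq:clone} says that $\rho(R\cup T)\leq-2$, a contradiction.
\end{proof}

For cliques of size $k$, two low vertices already suffice.

\begin{claim}\label{cl:Kk}
Let $K$ be a clique of size $k$ whose set $T$ of low vertices contains a full vertex and has size $t\geq2$. Then the following statements hold.
\begin{itemize}
\item[\rm(a)] All vertices of $T$ are full, and their extra edges end in one vertex $r$.
\item[\rm(b)] All vertices $v\in K\sm T$, with at most one exception, satisfy $s(v)\geq t-1$.
\item[\rm(c)] $t\leq k-3$.
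\item[\rm(d)] If $t=2$, then some $v\in K\sm T$ is not full or satisfies $s(v)\geq2$.
\end{itemize}
\end{claim}
\begin{proof}
Fix a proper $k$-coloring $\psi$ of $G$ and distinct $x,y\in T$, where $x$ is full.

(a) Let $xu$ be the extra edge at $x$. If $y$ is full, let $yu'$ be the extra edge at $y$; otherwise $y$ has none. Let $\Lambda_x$ and $\Lambda_y$ be the multisets of labels of $X_x$ and $X_y$. By Claim~\ref{cl:basic}(b), in every coloring of $G-\{x,y\}$, removing the label used at $u$ from $\Lambda_x$ gives the same multiset as removing the label used at $u'$ (if $u'$ exists) from $\Lambda_y$. If $\Lambda_x\neq\Lambda_y$, then the edge $xu$ always kills the same color, and Claim~\ref{cl:force} with $R=\ems$ contradicts Claim~\ref{cl:gap}. So $y$ is full, and $u$ and $u'$ always receive the same label.

Suppose that $u\neq u'$, say with $d(u)\geq d(u')$. Adding the bypass of $ux$ and $u'y$ to $G-\{x,y\}$ destroys all colorings and raises no degree above its value in $G$. If this graph had a proper $k$-coloring, we would obtain a non-empty set $R\neq V$ with $\rho(R)\leq0$. So it has none. It follows that $\psi(u)=\psi(u')$ and $d(u)>k/2$. Now replace the edge $yu'$ by an edge $yu$, which pairs the colors of $u$ matched on $ux$ with the equally labeled colors of $y$ matched on $yu'$. In every coloring of $G-\{x,y\}$ the new edge kills the same color as the old one. So the new configuration is uncolorable, and it is smaller by the third criterion. It has a non-empty set $S$ of potential at most $-2$. Then $\rho(S)\leq0$, so $S=V$, and hence $\rho(V)\leq-2$, a contradiction.

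(b) Call $v\in K\sm T$ \DF{replaceable} if
\begin{itemize}
\item $\psi(v)\neq\psi(r)$,
\item $r$ is not special or is adjacent to $v$, and
\item $s(v)\leq t-2$, or else $s(v)=t-1$ and no label is repeated in $X_x$.
\end{itemize}
We show that no such vertex exists. Let $X^*$ be the set of colors of $x$ matched on $xy$ if $s(v)\leq t-2$, and let $X^*=X_x$ otherwise. Replace each vertex of $T\cup\{v\}$ by a copy of $x$, with copies of the edges from $x$ to $V\sm(T\cup\{v\})$. Join any two copies by the identity matching on $X^*$. This is a configuration, since $\psi$ is still proper. It is smaller by the second criterion, since $s(v)\geq1$.

A coloring of the new configuration gives a coloring of $G-(T\cup\{v\})$ in which $x$ has $t+1$ available colors or an available color outside $X^*$. In the first case $x$ has a saving. In the second case we use this color, and $y$ has a saving. In both cases (G) colors $G$. So the new configuration is uncolorable and has a non-empty set $S$ of potential at most $-2$. No weight has decreased, and only the edge $vr$ was added. Hence $\rho(S)\leq0$ and $S=V$. But $v$ has lost an extra edge or has become full, and so $\rho(V)\leq-2$, a contradiction.

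This proves (b) if $r$ is not special. If $r$ is special, then it is low and lies outside $K$. Its neighbors in $K\sm T$ are covered by the argument above, and its non-neighbors by Claim~\ref{cl:basic}(c).

(c) Suppose that $t\geq k-2$. Claim~\ref{cl:twins}, applied to the clique $T$, shows that $r\notin K$. Let $v\in K$ satisfy $\psi(v)=\psi(r)$. Then $v\notin T$, and $v$ is not adjacent to $r$. We claim that
\begin{equation}\label{eq:rv}
\rho(S)>\alpha-2\quad\mbox{whenever }\{r,v\}\subseteq S\subseteq V\sm T .
\end{equation}
If $K\sm T\subseteq S$, then adding $T$ to $S$ lowers the potential by $\alpha$ or by $2\alpha-4$, according as $t=k-1$ or $t=k-2$, and \eqref{eq:rv} follows. Otherwise $K\sm T=\{u,v\}$ with $u\notin S$, and $\rho(S\cup K)\leq\rho(S)-\alpha+2$. If $S\cup K\neq V$, we use Claim~\ref{cl:gap}. If $S\cup K=V$, the bound improves by $2$, since $u$ has an extra edge or is not full. This proves \eqref{eq:rv}.

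Call a color of $r$ or $v$ an \DF{escape} if it is not matched to a color of $x$. No coloring of $G-(T\cup\{v\})$ uses an escape at $r$. Otherwise, restrict $X_r$ to this escape. Then $G-T$ becomes uncolorable by Claim~\ref{cl:basic}(b), and a critical subgraph contains both $r$ and $v$, contrary to \eqref{eq:rv}. In the same way, no coloring of $G-(T\cup\{r\})$ uses an escape at $v$.

Now identify $r$ and $v$ in $G-T$. The colors of the new vertex are the escapes of $r$, the escapes of $v$, and the pairs in $X_r\times X_v$ matched to a common color of $x$. They inherit labels and matchings, so that an escape of $r$ is matched only on former edges of $r$, and similarly for $v$. This is the step that creates repeated labels. There are at least $h'=\max\{0,h(r)+h(v)-k\}$ such colors, and we keep $h'$ of them. The result is a smaller configuration. It is uncolorable, since escapes cannot be used and a pair would give $x$ a saving. A critical subgraph contains the new vertex. The vertices $r$ and $v$ are not special, and $w_0(h(r))+w_0(h(v))\leq w_0(h')+\alpha$. So undoing the identification gives a set that violates \eqref{eq:rv}.

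(d) Suppose that $T=\{x,y\}$ and that every $v\in K\sm T$ is full with $s(v)=1$. By (G), no coloring of $G-K$, or of $G-K$ together with one vertex of $K\sm T$, gives $x$ a saving. If $r\in K$, then $r$ has no edge leaving $K$, and by (L2) at most $k/2$ of its colors kill two colors of $x$. Any other color would give $x$ a saving. So $r\notin K$.

Let $\f$ be a coloring of $G-K$, and let $\xi$ be the color of $x$ killed by $\f(r)$. For $v\in K\sm T$, let $D_v\neq\ems$ be the set of colors of $v$ that are not matched into $X_x\sm\{\xi\}$. All of them are killed in every coloring of $G-K$ that agrees with $\f$ at $r$.

Start with any set $R=R_0$ such that $r\in R_0\subseteq V\sm K$, and treat the vertices $v\in K\sm T$ in turn. If $q=\min\{2,|D_v|\}-e(v,R)$ is positive, enlarge $R$ by Claim~\ref{cl:force}, using $q$ colors of $D_v$ not killed from $R$. Note that $v$ has at most two edges leaving $K$. The increase of $\rho(R)$ at the turn of $v$, minus twice the final value of $e(v,R)$, is at most $-2$. It is at most $-3-\beta$ if $|D_v|\geq2$, and at most $-4$ if $e(v,R_0)=2$. Since $\rho(K)\leq2k-2$, $e(T,R)=2$ and $\rho(R\cup K)>-2$, we obtain
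\begin{equation}\label{eq:two}
\rho(R_0)>(1+\beta)\,|\{v:|D_v|\geq2\}|,\qquad\mbox{and}\qquad\rho(R_0)>2\ \mbox{ if some } e(v,R_0)=2 .
\end{equation}

Suppose that no matching $M_{vx}$ with $v\in K\sm T$ is perfect. Let $p$ be the number of colors that $r$ takes in colorings of $G-K$. Deleting them makes $G-K$ uncolorable. This yields a set $R_0\ni r$ with $\rho(R_0)\leq p+1$, and with $\rho(R_0)\leq0$ if $p=1$. So $p\geq2$. For each $v$ we have $|D_v|\geq2$ for all but at most one value of $\f(r)$. Choosing $\f$ suitably, \eqref{eq:two} gives $p+1>(1+\beta)(k-2)(1-1/p)$. This is false for $p=2$ and for $p=k$, and so by concavity for all $p$ in between.

Hence some $M_{vx}$ is perfect, and no label is repeated in $X_x$. Since no vertex is replaceable, $r$ is special and has no neighbor in $K\sm T$. For every edge $uv$ with $u\notin K$, add to $G-K$ the bypass of $rx$ and $uv$. The result is uncolorable, it has a proper $k$-coloring because $d(r)\leq k/2$, and no degree exceeds its value in $G$. A critical subgraph with $i\in\{1,2\}$ new edges yields a set $R_0\ni r$ with $e(v,R_0)\geq i$ and $\rho(R_0)\leq2i-2$. This contradicts Claim~\ref{cl:gap} or \eqref{eq:two}.
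\end{proof}

\section{Clusters and discharging}\label{sec:clusters}

Give each vertex the \DF{charge} $c(v)=d(v)-w(v)$. The total charge is $-\rho(V)<2$. If $v$ is full, then $c(v)=s(v)-1+2/k$. Otherwise $c(v)=s(v)+(\delta(v)+1)/k$, less $\beta$ if $v$ is special. So only the full low vertices have negative charge. In this section we pay for those covered by Claim~\ref{cl:twins}.

Let $T$ be a maximal set of full low vertices that are incident with no parallel edges and have the same closed neighborhood $N[T]$. We always write $t=|T|$, $t'=|T'|$, and so on. Put
$$D_T=\{v\in N[T]: s(v)\leq t/5\}.$$
We call $T$ a \DF{cluster} if $t\geq\lambda$ and $|D_T|\geq k+1-t/\lambda$. The set $T$ in Claim~\ref{cl:twins} is always contained in a cluster. For a cluster $T$, the set $D_T$ is a clique by Claim~\ref{cl:basic}(c), and its low vertices are exactly those of $T$ by Claim~\ref{cl:twins}. Every $v\in D_T$ satisfies
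\begin{equation}\label{eq:out}
\delta(v)+e(v,V\sm D_T)\leq s(v)+t/\lambda\leq0.201t .
\end{equation}
If $D_T$ meets $D_{T'}$ and $t\leq t'$, then $T'$ meets $D_T$ by \eqref{eq:out}, and so $T=T'$. Thus the cliques $D_T$ are pairwise disjoint.

A vertex $v\in N[T]$ is \DF{inner} for $T$ if it is adjacent to all of $D_T\sm\{v\}$, and \DF{outer} for $T$ otherwise. An inner vertex satisfies
\begin{equation}\label{eq:inner}
s(v)\geq e(v,V\sm (D_T\cup\{v\}))-t/\lambda .
\end{equation}
A cluster $T$ is \DF{needy} if fewer than $k/2500$ vertices $v\in D_T$ have $s(v)>10^4$. A set $I$ \DF{dominates} $T$ if at least $0.999k$ vertices of $D_T$ have a neighbor in $I$.

\begin{claim}\label{cl:pair}
Let $I$ be an independent set of size one or two, and let $\cF$ be a family of needy clusters not dominated by $I$. For $r\in I$, let $W_{\cF}(r)$ be the total size of the members of $\cF$ adjacent to $r$, and put $s'(r)=s(r)-0.999W_{\cF}(r)$.
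\begin{itemize}
\item[\rm(a)] $s'(r)\geq0$ for $r\in I$.
\item[\rm(b)] If $I=\{r,r'\}\subseteq N[T]$ for a cluster $T\notin\cF$, then $s'(r)+s'(r')\geq t-1$.
\end{itemize}
\end{claim}
\begin{proof}
For (a) we may assume that $I=\{r\}$, and we put $T=\ems$ and $t=0$. For (b) we may use (a). We may also assume that every member of $\cF$ has a neighbor in $I$. If $W_{\cF}(r)\geq2000k$, then $s'(r)\geq k$ and we are done. So the members of $\cF$ have total size less than $4000k$.

For $T'\in\cF$, at least $k/2000$ vertices $v\in D_{T'}$ have $s(v)\leq10^4$ and no neighbor in $I$. Each of them has at most $10001t'/\lambda$ neighbors outside $D_{T'}$. So we can greedily choose one such vertex, the \DF{proxy} of $T'$, for each $T'\in\cF$, in such a way that the proxies are independent. A proxy is adjacent to no other cluster $T''$, since it would then lie in $D_{T''}$.

Color all vertices except $I$, $T$, the members of $\cF$ and the proxies. Let $T'\in\cF$ and $x'\in T'$. If the proxy can be colored so that $x'$ has a saving, do so. Otherwise $x'$ has at most $t'+2$ available colors, and all but at most $10^4+2\leq t'/1000$ of them are matched to available colors of the proxy. At one neighbor of $x'$ in $I$, forbid the colors matched to the exceptions. However $I$ is then colored, the proxy can be colored so that $x'$ has a saving.

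Each $r\in I$ keeps at least $t-s'(r)$ colors. If (a) fails, we can color $r$. If (b) fails, then $r$ and $r'$ both keep colors, more than $t+1$ in total, and we can color them so that a vertex of $T$ has a saving. Now color the remaining proxies and apply (G). This colors $G$, a contradiction.
\end{proof}

Let $n_T(r)=|N(r)\cap D_T|$. A vertex $r$ is a \DF{junction} between two needy clusters $T$ and $T'$ if it is outer for both, $n_T(r),n_{T'}(r)\geq0.79k$, and
$$\sigma(r):=\delta(r)+d(r)-n_T(r)-n_{T'}(r)\leq0.55k .$$
A junction determines its two clusters, and it is inner for no cluster. Let $\Gamma$ be the graph whose vertices are the needy clusters and whose edges are the junctions.

\begin{claim}\label{cl:junction}
The following statements hold.
\begin{itemize}
\item[\rm(a)] $\Gamma$ is a forest; in particular, it has no parallel edges.
\item[\rm(b)] If $r$ is a junction between $T$ and $T'$, then every $a\in D_T\sm N(r)$ is adjacent to every $b\in D_{T'}\sm N(r)$.
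\item[\rm(c)] If $T,r,T',r',T''$ is a path in $\Gamma$ with $\sigma(r),\sigma(r')<0.1k$, and $a\in D_T\sm N(r)$ and $b\in D_{T''}\sm N(r')$, then $\{a,r,r',b\}$ is not independent.
\end{itemize}
\end{claim}
\begin{proof}
In each case, color all vertices except the junctions and the cliques $D_T$ involved. A junction $r$ has at most $\sigma(r)$ unavailable colors, and by \eqref{eq:out} a vertex of one of the cliques has at most $0.201k$. By (G) it suffices to create a saving in each cluster involved.

On a cycle $T_1,r_1,\dots,T_m,r_m$, for $i=1,\dots,m$ in turn, give $r_i$ and one of its non-neighbors in $D_{T_i}$ colors that are tied at a vertex of $T_i$. This is possible because $0.55k+1+0.201k<k$.

If (b) fails, color $a,r,b$ so that consecutive colors are tied at a vertex of $T$ and at a vertex of $T'$, respectively. There are $k$ such triples of colors, and at most $0.952k$ of them contain an unavailable color. The same argument with $a,r,r',b$ proves (c).
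\end{proof}

Every vertex $v$ with $s(v)>10^4$ now sends charge to clusters by the following rules. This includes every outer vertex.
\begin{description}
\item[(R1)] It sends $0.52t$ to each needy cluster $T$ for which it is outer, unless it is a junction between $T$ and another cluster.
\item[(R2)] If it is a junction between $T$ and $T'$, it sends $n_{T'}(v)-0.502k+0.2\sigma(v)$ to $T$, and the symmetric amount to $T'$.
\item[(R3)] If it is inner for exactly one cluster, it sends that cluster what remains of $0.998s(v)$ after (R1). If it is inner for several clusters, it sends $0.49k$ to each.
\end{description}
Let $W(v)$ be the total size of the needy clusters for which $v$ is outer.

\begin{claim}\label{cl:afford}
No vertex $v$ sends more than $0.998s(v)$. If $s(v)>10^4$ and $v$ is inner for $T$, then it sends at least $0.476\min\{s(v),k\}$ to $T$.
\end{claim}
\begin{proof}
A junction $v$ sends at most $s(v)-0.004k$, and $s(v)<2k$. If $v$ is inner for $m\geq2$ clusters, then $s(v)\geq0.499mk+W(v)$, which is enough.

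Let $v$ be inner for exactly one cluster. If $\{v\}$ dominates none of the clusters counted by $W(v)$, we apply Claim~\ref{cl:pair}(a). Otherwise \eqref{eq:inner} gives $s(v)\geq0.998k$ and $W(v)\leq s(v)+k/\lambda$. In both cases $W(v)\leq1.002s(v)$, so at least $0.476s(v)$ remains for (R3).

Finally, let $v$ be neither a junction nor inner for any cluster. By Claim~\ref{cl:pair}(a) we may assume that $\{v\}$ dominates an adjacent needy cluster $T$. Take $a\in D_T\sm N(v)$. If $\{v,a\}$ dominates no other needy cluster adjacent to $v$, then Claim~\ref{cl:pair}(b) gives $s(v)\geq0.79W(v)$. If it dominates such a cluster $T'$, then $n_{T'}(v)\geq0.798k$ by \eqref{eq:out}. Since $v$ is not a junction, $\sigma=\delta(v)+d(v)-n_T(v)-n_{T'}(v)$ exceeds $0.55k$. Now $s(v)\geq0.797k+\sigma$ and $W(v)\leq2k+\sigma$, which gives $0.52W(v)\leq0.998s(v)$.
\end{proof}

A needy cluster $T$ is a \DF{link} if $N[T]\sm D_T$ consists of exactly two vertices, and each of them is a junction $r$ between $T$ and another cluster with $\sigma(r)<0.1k$.

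\begin{claim}\label{cl:income}
If a cluster $T$ is not a link and is incident with $q$ edges of $\Gamma$, then it receives at least $t+0.006qk$.
\end{claim}
\begin{proof}
If $T$ is not needy, then $q=0$, and $T$ receives more than $k$ from $D_T$. So let $T$ be needy, and let $g(v)$ be the amount that $v$ sends to $T$. Every inner vertex $v\notin D_T$ has $g(v)\geq0.095t$. We show that
\begin{description}
\item[$(**)$] two non-adjacent inner vertices send at least $0.57t$, and three independent inner vertices send at least $t$.
\end{description}
These vertices lie outside $D_T$. A vertex that is inner for several clusters sends $0.49k$. This settles every pair containing it, and then every triple containing it, once the bound for pairs is known. So assume that the vertices in question are inner only for $T$. Let $b(v)$ count the edges from $v$ to vertices that lie neither in $D_T$ nor in a needy cluster. By \eqref{eq:inner},
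\begin{equation}\label{eq:gift}
g(v)=0.998s(v)-0.52W(v)\geq0.478s(v)+0.52\big(b(v)-t/\lambda\big).
\end{equation}

Consider a non-adjacent pair $r,r'$. If it dominates no other needy cluster adjacent to $r$ or $r'$, then it sends at least $0.998(t-1)$ by Claim~\ref{cl:pair}(b). Otherwise it dominates such a cluster $T'$, and $b(r)+b(r')\geq0.999k-t'$. If $T'$ is adjacent to both vertices, then $s(r)+s(r')\geq0.999k+t'-2t/\lambda$, and the pair sends at least $0.95k$ by \eqref{eq:gift}. If $T'$ is adjacent to just one of them, then $s(r)+s(r')\geq t'+t/5-t/\lambda$, and the pair sends at least $0.477k+0.095t$. This proves the bound for pairs.

For a triple we are done unless each of its three pairs is of the last kind. No cluster is adjacent to exactly one vertex of each of the three pairs, so two different clusters $T',T''$ occur. Summing over the triple, we get $\sum b\geq1.998k-t'-t''$ and $\sum s\geq t'+t''+t/5-2t/\lambda$. By \eqref{eq:gift}, the triple sends at least $0.95k+0.095t$. This proves $(**)$.

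Next let $r$ be a junction between $T$ and $T'$, and take $a\in D_T\sm N(r)$. By Claim~\ref{cl:junction}(b), the clique $D_{T'}$ contributes at least $|D_{T'}|-n_{T'}(r)$ to $b(a)$, and this number is at most $0.21k$. Different junctions at $T$ lead to different clusters $T'$. Moreover, \eqref{eq:inner} gives $g(a)\geq0.998(b(a)-t/\lambda)-10^4$, even if $s(a)\leq10^4$. So we may credit $r$ with at least $0.497k+0.2\sigma(r)$, using only charge sent by $r$ and by $D_T$.

The claim follows if $q\geq3$. If $q=2$, then $T$ receives $0.994k$ and, not being a link, a further $0.095t$ or $0.02k$. This suffices.

Let $q\leq1$. Every outer vertex accounts for $0.52t$, or for $0.497k$ if it is the junction. So two outer vertices suffice, and by $(**)$ so does one outer vertex together with a non-adjacent inner pair. If the inner vertices contain a clique of size $k$ that includes $T$, then by Claim~\ref{cl:Kk}(b),(c) two of its vertices have $s\geq t-1$. They send at least $0.94t$, and the remaining vertex of $N[T]$ supplies the rest.

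In the only case left, all $k+1$ vertices of $N[T]$ are inner, $q=0$, and no single vertex meets all their non-edges. Then there are two disjoint non-edges or three independent vertices, and $(**)$ applies.
\end{proof}

Each cluster that is not a link now gives $1$ to each of its vertices and $0.006k$ to each link adjacent to it in $\Gamma$, and it discards the rest. Each link hands all it has received to its own vertices. Denote the new charges by $c'$, so that $c'(V)<2$. Let $P_0$ consist of the cliques $D_T$ of all links and of all junctions between two links.

\begin{claim}\label{cl:links}
If $P_0\neq\ems$, then $c'(P_0)-\eta\,e(P_0,V\sm P_0)\geq2$.
\end{claim}
\begin{proof}
Every link has degree two in the forest $\Gamma$. So the links are partitioned into the interiors of paths $T_0,r_0,T_1,\dots,T_m,r_m,T_{m+1}$ in which $T_1,\dots,T_m$ are links and $T_0,T_{m+1}$ are not. For such a path put $D_i=D_{T_i}$, $A_i=D_i\sm N(r_i)$ and $B_i=D_{i+1}\sm N(r_i)$; these sets are non-empty. It suffices to prove the inequality for
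$$P=D_1\cup\dots\cup D_m\cup\{r_1,\dots,r_{m-1}\},$$
a set of $mk-1$ vertices.

For $1\leq i<m$, the edges from $r_i$ to $D_i\cup D_{i+1}$ and from $A_i$ to $B_i$ number at least $2(k-1)-|A_i|-|B_i|+|A_i||B_i|\geq2k-3$. Claim~\ref{cl:junction}(c) supplies at least $m-2$ further edges, all different. Hence
$$2e(P)\geq m(k-1)(k-2)+2(m-1)(2k-3)+2(m-2)=\alpha mk-4k+2,$$
and so $c(P)\geq e(P,V\sm P)-3k$.

Charge leaves $P$ only by (R1), at the rate $0.52$ per edge from $P$ to a cluster outside $P$. So every edge leaving $P$ contributes at least $1-0.52-\eta>0$ to the required inequality. By Claim~\ref{cl:junction}(b), at least $k-2+|A_0|$ edges join $D_1$ to $A_0\cup\{r_0\}$, and each of them contributes $1-\eta$. In addition, $T_1$ receives at least $|D_0|-|A_0|-0.502k$ from $r_0$ and $0.006k$ from $T_0$. These amounts add up to at least $1.503k$. The other end of the path yields the same, and $3.006k-3k\geq2$.
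\end{proof}

For $v\notin P_0$ with $s(v)\geq2$ we have
\begin{equation}\label{eq:keep}
c'(v)\geq\max\{1,s(v)/1000\}.
\end{equation}
For $v\notin P_0$ with $s(v)\leq1$ we have $c'(v)=c(v)+1$ if $v$ lies in a cluster, and $c'(v)=c(v)$ otherwise. A full low vertex in no cluster is called \DF{unpaid}.

\section{Removing vertices and cliques}

Starting with $U=V\sm P_0$, we shrink $U$ step by step. For $v\in U$, let $d_U(v)$ be its degree in $G[U]$, and let $p(v)=d(v)-d_U(v)$. Given a clique $K\subseteq U$ and $v\in K$, let $\ep(v)=d_U(v)-|K|+1$ be the number of extra edges at $v$ inside $U$, and put
$$\nu(v)=c'(v)+\eta\big(p(v)-\ep(v)\big).$$
We call $v\in K$ \DF{good} if $s(v)\leq1$ and $\ep(v)>s(v)$. Apply the following two operations as long as possible.
\begin{description}
\item[(D1)] Remove a vertex $v$ with $c'(v)+\eta(p(v)-d_U(v))\geq2/3$.
\item[(D2)] If (D1) does not apply, remove a clique $K$ with $|K|\geq k/(20C)$ and $\nu(K)\geq0.95$.
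\end{description}
Here, as elsewhere, $\nu(K)$ is the sum over $K$. The quantity $\Psi=c'(V\sm U)-\eta\,e(U,V\sm U)$ increases by at least $2/3$ under (D1), and by at least $0.95$ under (D2).

A vertex $v\in U$ has $c'(v)\geq-1$, and it has $c'(v)\geq0.94$ if $d(v)<k/100$. Together with \eqref{eq:keep}, this shows that whenever (D1) does not apply,
\begin{equation}\label{eq:live}
s(v)\leq2000C\quad\mbox{and}\quad d_U(v)\geq k/(5C)\qquad\mbox{for all }v\in U .
\end{equation}

\begin{claim}\label{cl:clique}
Suppose that {\rm(D1)} does not apply, and let $K\subseteq U$ be a clique of size $k+1-j\geq k/(20C)$.
\begin{itemize}
\item[\rm(a)] If $\nu(K)<0.95$ and $j\geq k^{0.45}$, then $\ep(K)\geq j|K|/(7C)$.
\item[\rm(b)] If $\nu(K)<0.95$ and $j<k^{0.45}$, then $K$ has at least $k/(140C)$ good vertices.
\item[\rm(c)] If $\nu(K)\geq0.95$, then $c'(K)+\eta p(K)\geq2$.
\end{itemize}
\end{claim}
\begin{proof}
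Let $K$ contain $\ell$ low vertices and $q$ vertices with $s>\ell/5$. Suppose that $K$ contains an unpaid vertex. Applying Claim~\ref{cl:twins} to $K$ without these $q$ vertices, we see that $\ell<\lambda(j+q)$. If $\ell\geq10^{17}j$, then $q\geq10^4$, and by \eqref{eq:keep} the $q$ vertices have total charge at least $2\ell$. In that case we use half of their charge to give $1$ to every unpaid vertex of $K$, and regard these vertices as paid. This does not change $c'(K)$. Hence we may assume that
\begin{equation}\label{eq:few}
\mbox{$K$ has no unpaid vertex, or no charge was moved and }\ell<10^{17}j .
\end{equation}

Put $\gamma(v)=\nu(v)+2\eta\ep(v)=c'(v)+\eta(j+s(v)-\delta(v))$. We have the following lower bounds, where $1$ is to be subtracted for an unpaid vertex. The last column assumes that $j<k^{0.45}$.
$$\begin{array}{l|c|c}
\mbox{type of }v&\gamma(v)&\nu(v)\mbox{ if $v$ is not good}\\\hline
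\mbox{full and low}&2/k+\eta j&(j+1)/k\\
\mbox{low, not full}&\min\{(j+1)/k,\,0.45\}&(j+1)/k\\
\mbox{full with }s(v)=1&2/k+\eta(j+1)&2/k+\eta(j-1)\\
\mbox{any other}&c'(v)\geq1/2&c'(v)-o(1)
\end{array}$$
For a good vertex, the bound in the last column holds after subtracting $2\eta(j+1)$.

If $K$ has no unpaid vertex, or if $\eta j\geq2$, then $\gamma(v)\geq j/(3k)$ for all $v\in K$. Otherwise, by \eqref{eq:few}, $K$ has at least $k/2$ high vertices, each with $\gamma(v)\geq\eta j/4$, and so
\begin{equation}\label{eq:gamma}
\gamma(K)\geq Cj/8-10^{17}j\geq4j .
\end{equation}
In every case $\gamma(K)\geq j|K|/(3k)$, which implies (a).

For (b), let $\Sigma$ be the sum over $K$ of the bounds in the last column. We show that $\Sigma\geq0.49(j+1)$. This is clear if there is no unpaid vertex. Otherwise, if $j\geq2$, then $\Sigma\geq C(j-1)/2-10^{17}j$. Let $j=1$. If $\ell=1$, then $\Sigma\geq1$. If $\ell=2$, then $\Sigma\geq1-o(1)$ by Claim~\ref{cl:Kk}(d). If $\ell\geq3$, then $\Sigma\geq k/2$ by Claim~\ref{cl:Kk}(b) and \eqref{eq:few}. So the number $m$ of good vertices satisfies $2\eta(j+1)m>0.49(j+1)-0.95\geq0.015(j+1)$, and (b) follows.

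For (c), note that $c'(K)+\eta p(K)=\nu(K)+\eta\ep(K)=\gamma(K)-\eta\ep(K)$. So we may assume that $\eta\ep(K)<2$ and $\gamma(K)<4$. Then $j<k^{0.45}$, and by \eqref{eq:gamma} no vertex of $K$ is unpaid. Every $v\in K$ has $c'(v)\geq2/k$, which suffices if $j=1$. If $j\geq2$, then at least $0.9k$ vertices have $\ep(v)=0$, and each of them has $c'(v)+\eta p(v)=\nu(v)\geq3/k$.
\end{proof}

\begin{claim}\label{cl:nonempty}
The process ends with $U\neq\ems$.
\end{claim}
\begin{proof}
Otherwise $\Psi=c'(V)<2$ at the end. By Claim~\ref{cl:links} we have $P_0=\ems$, and there were at most two steps. By Claim~\ref{cl:clique}(c), the last step removed a single vertex $v$. It increased $\Psi$ by $c'(v)+\eta d(v)$, so $d(v)<k/100$ and $c'(v)\geq0.94$.

If the first step was (D2), then (D1) did not apply to $v$ at the start, and so $\eta d(v)>c'(v)-2/3$. Then $c'(V)>0.95+1.88-2/3>2$. Hence $V=\{u,v\}$. Now Claim~\ref{cl:basic}(a) gives $e(V)\geq h(u)h(v)$. Since $w\leq2h-2$ at both vertices, we obtain $\rho(V)\leq-2$, a contradiction.
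\end{proof}

\section{Coloring the remaining vertices}\label{sec:coloring}

Let $U$ be the final set. We show that a coloring of $G-U$ extends to $G$. By \eqref{eq:live} and Claim~\ref{cl:basic}(a), the vertices of $U$ have degree at most $k+O(1)$, and any two of them are joined by $O(1)$ edges. We use the Chernoff bounds, the Lov\'asz Local Lemma, and the following theorem of Haxell \cite{Haxell}: if the vertex set of a graph of maximum degree at most $\Delta$, where $\Delta\geq1$, is partitioned into classes of size at least $2\Delta$, then some independent set meets every class.

A clique in $U$ is \DF{big} if it has size $k+1-j$ with $j<k^{0.45}$. Choose a family $\cK$ of disjoint big cliques whose union $Q$ is as large as possible. Let $K\in\cK$. For $v\in K$, both $\delta(v)$ and the number of extra edges at $v$ are $O(k^{0.45})$. By Claim~\ref{cl:clique}(b), $K$ has $\Omega(k)$ good vertices.

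Call $z\in K$ \DF{clean} if at most $3\sqrt k$ of its colors have a label that is repeated in $X_z$. Call $y\in K\sm\{z\}$ \DF{idle for $z$} if at least $\sqrt k$ colors of $y$ are unmatched on the main edge $yz$. The following hold as long as only $O(k^{0.47})$ vertices of $K$ are colored.
\begin{description}
\item[(K1)] An uncolored vertex that is idle for $z$ can be colored so as to give $z$ a further saving. If $z$ is not clean, then all other vertices of $K$ are idle for $z$.
\item[(K2)] If two uncolored good vertices $z$ and $z'$ have $s(z)+1$ and $s(z')$ savings, respectively, then the coloring extends to $K$.
\end{description}
For (K1), note that by (L2) a matching at a vertex that is not clean has at most $k-1.5\sqrt k$ pairs. For (K2), color the vertices that are not good, then the other good vertices, then $z'$, and finally $z$.

A vertex of $U\sm K$ is \DF{close} to $K$ if it has fewer than $k^{0.9}$ non-neighbors in $K$. Such a vertex lies outside $Q$ and is close to no other member of $\cK$. By the choice of $\cK$, it has a non-neighbor in $K$.

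\begin{claim}\label{cl:close}
At most one vertex is close to a given $K\in\cK$.
\end{claim}
\begin{proof}
Suppose that $u$ and $u'$ are close to $K$. By the choice of $\cK$, we can find non-neighbors $y\in K$ of $u$ and $y'\in K$ of $u'$ such that either $y\neq y'$, or $y=y'$ and $u$ is not adjacent to $u'$. Take good vertices $z,z'$ that are joined to each of $u,u',y,y'$ by exactly one edge. Color $G-(K\cup\{u,u'\})$. Every uncolored vertex has $k-o(k)$ available colors.

We find $k/4$ colorings of $\{u,y\}$, any two of which differ at both vertices, such that each gives a saving to $z$, and also to $z'$ if $z'$ is clean. If $z'$ is not clean, take colors tied at $z$. Let $z'$ be clean. If $u$ or $y$ has $k/3$ available colors that kill no available color of $z$, combine these with the colors tied to them at $z'$. Otherwise at least $k/3-o(k)$ colors of $z$ are matched to available colors of both $u$ and $y$. They have distinct labels, and we use those whose labels are not repeated in $X_{z'}$.

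If $y\neq y'$, take any of these colorings and give $u',y'$ colors tied at $z$. Let $y=y'$. Each of the colorings kills at most one available color of $z$. If one of them kills none, take it and color $u'$ arbitrarily. Otherwise they kill different colors, and so for one of them $u'$ has an available color that kills no further color of $z$. In all cases $z$ has two savings. By (K1) and (K2), $G$ is colorable, a contradiction.
\end{proof}

If a vertex $u_K$ is close to $K$, fix a non-neighbor $y_K\in K$ and call $\{u_K,y_K\}$ a \DF{group}. Every other vertex of $U$ forms a group by itself.

Now fix a coloring of $G-U$. For $v\in U$, replace $X_v$ by a set of exactly $f(v)=d_U(v)-s(v)\geq k/(10C)$ available colors. From here on we work in $G[U]$ with these sets; (K1) and (K2) remain valid.

An \DF{option} for a vertex $z$ is a set of neighbors of $z$ of one of the following kinds.
\begin{description}
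\item[(O1)] A vertex $u$ with $f(u)>f(z)+k^{0.9}$.
\item[(O2)] A vertex $u$ joined to $z$ by parallel edges, with $f(u)>f(z)/2+k^{0.9}$.
\item[(O3)] Two non-adjacent vertices $u,u'$ with $f(u)+f(u')>f(z)+2k^{0.9}$.
\end{description}
If each vertex of an option has lost at most $k^{0.9}$ colors, then the option can be colored so as to give $z$ a further saving. For (O1) and (O3) this is the pigeonhole principle. For (O2), condition (L2) shows that at most $f(z)/2$ colors of $u$ kill two different colors along two given edges.

Let $B\supseteq Q$ be the set of vertices with at least $k^{0.7}$ neighbors in $Q$. A vertex of $U\sm B$ is \DF{rich} if it has at least $k^{0.4}$ disjoint options within $U\sm B$. Let $Y$ be the set of vertices of $U\sm B$ with at least $k^{0.95}$ rich neighbors.

\begin{claim}\label{cl:order}
The set $U\sm(B\cup Y)$ has an ordering $v_1,v_2,\dots$ in which each $v_i$ has at least $k^{0.1}$ neighbors in $B\cup Y\cup\{v_1,\dots,v_{i-1}\}$.
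\end{claim}
\begin{proof}
Build the ordering greedily, and suppose that a non-empty set $U'$ is left over. Call a vertex of $U'$ \DF{plain} if it is not rich. Every vertex of $U'$ has fewer than $k^{0.1}$ neighbors outside $U'$ and fewer than $k^{0.95}$ rich neighbors. So plain vertices exist. For a plain vertex $z$, delete from $N(z)\cap U'$ a maximal family of disjoint options, and call the rest $N'(z)$. This set contains no option for $z$, and all but $O(k^{0.4})$ edges at $z$ end in it.

First let $z$ be a plain vertex with $f(z)$ minimum, and let $K$ be the set of plain vertices in $N'(z)$. By (O2) and (O3), $K$ is a clique of size $f(z)-O(k^{0.95})$. By (O1), $\ep(u)=O(k^{0.95})$ for all $u\in K$. So Claim~\ref{cl:clique}(a) gives $|K|=k-O(k^{0.95})$. Hence every plain vertex has $f=k-o(k)$.

Now let $z$ be any plain vertex. By (O2), $N'(z)$ contains $k-o(k)$ plain vertices. By (O3), every $u\in N'(z)$ is adjacent to all of them other than itself, and so $f(u)=k-o(k)$. Applying (O2) and (O3) again, we see that $N'(z)\cup\{z\}$ is a clique of size $d_U(z)-O(k^{0.4})$.

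Let $K$ be this clique for a plain vertex $z$ with $d_U(z)$ maximum, and write $|K|=k+1-j$. Its plain vertices have $\ep=O(k^{0.4})$, and its fewer than $k^{0.95}$ other vertices have $\ep\leq j+O(1)$. By Claim~\ref{cl:clique}(a), $j<k^{0.45}$. So $K$ is a big clique disjoint from $Q$, contrary to the choice of $\cK$.
\end{proof}

The neighbors of $v_i$ in Claim~\ref{cl:order} are its \DF{supporters}. We now make two random choices. In both, each bad event is a deviation of a sum of independent bounded variables. It has probability $\exp(-\Omega(k^{0.005}))$ by the Chernoff bounds, and it is determined by the choices made within bounded distance of one vertex. Since degrees are $O(k)$, the Local Lemma avoids all bad events.

First, let each vertex of $U\sm B$ independently become a \DF{seed} with probability $k^{-0.9}$, a \DF{reserve} with probability $k^{-0.11}$, and neither otherwise. We fix an outcome with the following properties.
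\begin{description}
\item[(S1)] Every vertex is adjacent to at most $2k^{0.1}$ seeds and at most $2k^{0.89}$ reserves.
\item[(S2)] Every vertex of $Y$ is adjacent to at least $k^{0.05}/2$ rich seeds.
\item[(S3)] Every $v_i$ has at least $k^{0.1}/2$ supporters that are not reserves.
\item[(S4)] Every rich vertex has at least $k^{0.18}/2$ disjoint options consisting of reserves.
\end{description}
The \DF{tracked sets} are the sets in (S2) and (S3), the union of the options in (S4) for each rich vertex, and the sets $N(v)\cap Q$ for $v\in B$.

Second, we choose a random \DF{plan} for $K\in\cK$ as follows, ignoring $u_K$ and $y_K$ if they do not exist. Pick uniformly an ordered pair $z,z'$ of good vertices that are joined by exactly one edge to each other, to $u_K$ and to $y_K$. Select $s(z)+1$ extra edges at $z$, and $s(z')$ extra edges at $z'$ other than $z'u_K$. The other ends of the selected edges, apart from $u_K$, are the \DF{helpers}.

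For each selected main edge leading to a helper $u$, pick a \DF{partner} uniformly among the vertices of $K$ that have no neighbor in the group of $u$ and differ from $z$, $z'$, $y_K$, the helpers and the previous partners. Here $u$ lies outside $K$ and is not close to $K$, and a group of size two belonging to another clique has $O(k^{0.9})$ neighbors in $K$. So there are at least $k^{0.9}/2$ choices.

The vertices $z,z'$ and the partners are \DF{marked}. A given vertex of $K$ is $z$ or $z'$ with probability $O(1/k)$, and it is marked with probability $O(k^{-0.9})$. Plans for different cliques \DF{clash} if two of their marked vertices are adjacent.

Sample $\lceil k^{0.01}\rceil$ independent plans for each $K\in\cK$. Let $F$ consist of all their partners and all their helpers outside $B$. A plan contributes at most six vertices to $F$, and the expected number of plans contributing a given vertex is $O(k^{-0.29})$. In expectation, a vertex is a helper in $O(k^{0.01})$ plans, a member of $\cK$ contains $O(k^{0.46})$ helpers, and any fixed plan clashes with $O(k^{-0.44})$ others. So there is an outcome with the following properties.
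\begin{description}
\item[(P1)] $F$ contains at most a tenth of each tracked set, and at most $k^{0.8}$ neighbors of each vertex.
\item[(P2)] Every vertex is a helper in at most $k^{0.02}$ plans, and every $K\in\cK$ contains at most $k^{0.47}$ helpers.
\item[(P3)] Every sampled plan clashes with at most $k^{0.005}$ others.
\end{description}
By Haxell's theorem we can keep one plan for each $K$ so that no two clash. Then no helper is marked, and no vertex in a group of size two is marked.

Let $Z$ be the set of rich seeds outside $F$. Each $z\in Z$ has $\Omega(k^{0.18})$ disjoint options consisting of reserves outside $F$; divide them evenly into $s(z)+1$ classes. By (S1), each of these options meets at most $4k^{0.1}$ of those belonging to other seeds. By Haxell's theorem we can assign $s(z)+1$ options to each $z\in Z$ so that all assigned options are disjoint.

We next describe how a group is colored. Suppose that it contains a helper $u$ for a clean vertex $z$, where $z$ stands for either of the two good vertices of a plan. Forbid at $u$ all colors matched to a color of $z$ whose label is repeated in $X_z$. If the main edge $zu$ has a partner $y$ that is not idle for $z$, then only $O(\sqrt k)$ colors of $z$ are not matched, on the main edge $yz$, to an available color of $y$. Forbid also all colors of $u$ matched to these. By (P2), each vertex has $O(k^{0.52})$ forbidden colors in total.

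Color the group with available colors that are not forbidden. For a group $\{u_K,y_K\}$, use colors tied at the first good vertex of the plan for $K$. Then consider the triples $u,z,y$ above in turn. If $u$ kills a color $\xi$ of $z$, give $y$ the color matched to $\xi$, unless this color has just been killed. In the exceptional case it was killed by another partner, since $y$ has no neighbor in the group. As there are no clashes, this partner lies in the same clique. In either case, a partner adjacent to $z$ now carries the label used at $u$.

Finally, we color $U$ in the following order, skipping vertices that are already colored.
\begin{enumerate}
\item Color the assigned options so that each $z\in Z$ obtains $s(z)+1$ savings. By (S1), no vertex loses more than $k^{0.9}$ colors.
\item Color the helpers outside $B$, with their partners as described. By (S1) and (P1), each of these helpers has $\Omega(k)$ available colors.
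\item Color the vertices $v_i\notin Z$ in reverse order, then $Y\sm Z$, and then $Z$. By (S2), (S3) and (P1), each of these vertices $v\notin Z$ has more than $s(v)$ uncolored neighbors at its turn. The vertices of $Z$ have enough savings.
\item Color the groups contained in $B\sm Q$, with their partners. The only colored vertices of $Q$ are partners, so by (P1) there are $\Omega(k^{0.7})$ available colors.
\item Color the groups of size two and the remaining helpers in $Q$, with their partners. By (P2), only $O(k^{0.47})$ vertices of each $K\in\cK$ are colored up to the end of this step. So the vertices of these groups have $k-o(k)$ available colors.
\item Complete the cliques $K\in\cK$ one after another.
\end{enumerate}

It remains to justify the last step. Let $z$ be one of the two good vertices in the plan for $K$. If $z$ is not clean, then (K1) supplies the required savings from unmarked vertices. If $z$ is clean, we show that it obtains one saving for each selected edge. The edge $zu_K$, if selected, is served by the tied colors of $u_K$ and $y_K$. A main edge with an idle partner is served now by (K1). A helper that kills no color of $z$ yields one saving for each of its edges to $z$.

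Sort the other helpers of $z$ by the labels of their colors. These labels are not repeated in $X_z$, so all vertices carrying one of them together kill just one color of $z$. Hence the helpers with a given label, joined to $z$ by $\mu$ edges in total, yield $\mu-1$ savings. This serves all their edges to $z$ that are not main edges. If one of their main edges to $z$ has a partner that is not idle, then some partner adjacent to $z$ carries the same label, and we obtain $\mu$ savings.

Thus (K2) applies to every $K\in\cK$, and $G$ is colorable. This contradiction completes the proof of Theorem~\ref{thm:potential}. \qed

\section{List-critical graphs with few edges}\label{sec:critical}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $G$ cannot be colored from lists $L(v)$ of size $k$. Put $X_v=\{v\}\times L(v)$, give $(v,a)$ the label $a$, and match equally labeled colors along every edge. This is an uncolorable configuration in which all vertices are full. By Theorem~\ref{thm:potential}, the vertex set $S$ of a critical subgraph satisfies $\alpha|S|-2e(S)\leq-2$, contrary to the hypothesis.
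\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
If $\chi(G)=k+1$, then $G$ is $(k+1,\chi)$-critical. Otherwise $\chi(G)\leq k$. In the preceding proof we then have $S=V(G)$, because all proper induced subgraphs of $G$ are $k$-choosable. So $2|E(G)|\geq\alpha n+2$. The remaining statements follow from Theorem~\ref{thm:KY}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
Let $G$ be a $(k+1,\chi)$-critical graph of order $n$ with $2|E(G)|<\alpha n+2$. By Proposition~\ref{prop:extension} with $A=\ems$, every non-empty set $R\neq V(G)$ can be enlarged without increasing $\alpha|R|-2e(R)$. Hence $2e(R)<\alpha|R|+2$ for all $R$. By Theorem~\ref{thm:main}, each graph $G-v$ is $k$-choosable. Deleting a vertex lowers the choice number by at most one, so $G$ is $(k+1,\lcn)$-critical. Together with Theorem~\ref{thm:critical}, this shows that
$$f_k^\ell(n)=f_k(n)\quad\mbox{whenever}\quad2f_k(n)<\alpha n+2 .$$
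The condition holds for $n=k+1$. It holds for $n=2k$, since $f_k(2k)=k^2+k-2$ by Gallai \cite{Gallai}, and for $n=2k+2$, since $f_k(2k+2)=(k+1)^2-3$ by Kostochka and Stiebitz \cite{KS99}. The Haj\'os construction with $K_{k+1}$ adds $k$ vertices and $\alpha k/2$ edges, so the condition passes from $n$ to $n+k$. This proves the first statement, and the second then follows from Theorem~\ref{thm:critical}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The labels cannot be dropped from Theorem~\ref{thm:potential}, and the bound of Theorem~\ref{thm:critical} fails for the DP-chromatic number. For $k=3$ this follows from a construction of Bradshaw, Choi, Kostochka, and Xu \cite{BCKX2}. For even $k\geq4$, take a cycle of length $m$ with $k/2$ parallel edges in place of each edge. Its DP-chromatic number is $k+1$ by a result of Bernshteyn, Kostochka, and Pron \cite{BKP}, and its proper subgraphs are $(k-1)$-degenerate. Keep one edge of each parallel class, and replace every other edge $uv$ by a $K_k$ with one vertex joined to $u$ and the other $k-1$ joined to $v$. Such a $K_k$ can forbid any prescribed matching between the colors of $u$ and $v$, and it never forbids more than a matching. So the resulting simple graph is critical for the DP-chromatic number. For every $m$, its average degree is
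$$k+\frac{(k-2)^2}{k^2-2k+2}<k+1-\frac2k .$$

Two questions remain. The first is whether Theorem~\ref{thm:main} holds for all $k\geq3$; the value of $k_0$ given by our proof is enormous. The second is the inequality $f_k^\ell(n)\geq f_k(n)$ from \cite{KSS} in the residue classes not covered by Corollary~\ref{cor:values}. For $k\geq k_0$, Theorem~\ref{thm:critical} and the Haj\'os construction show that it holds for all $n\geq k+2$ up to an additive term that depends only on $k$.

\begin{thebibliography}{99}\small

\bibitem{BKP} A. Bernshteyn, A. Kostochka, and S. Pron, On DP-coloring of graphs and multigraphs, {\em Sib. Math. J.} {\bf 58} (2017).

\bibitem{BL} A. Bernshteyn and E. Lee, Weak degeneracy of graphs, {\em J. Graph Theory} {\bf 103} (2023).

\bibitem{Bradshaw} P. Bradshaw, Density of list- and correspondence-critical graphs, arXiv:2608.06757.

\bibitem{BCKX} P. Bradshaw, I. Choi, A. Kostochka, and J. Xu, A lower bound on the number of edges in DP-critical graphs, arXiv:2409.00937.

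\bibitem{BCKX2} P. Bradshaw, I. Choi, A. Kostochka, and J. Xu, A lower bound on the number of edges in DP-critical graphs. II. Four colors, arXiv:2410.01191.

\bibitem{CKR} I. Choi, H. A. Kierstead, and L. Rabern, The list version of the Borodin--Kostochka conjecture for graphs with large maximum degree, {\em Discrete Math.} {\bf 346} (2023).

\bibitem{CR} D. W. Cranston and L. Rabern, Edge lower bounds for list critical graphs, via discharging, arXiv:1602.02589.

\bibitem{Dirac} G. A. Dirac, A theorem of R. L. Brooks and a conjecture of H. Hadwiger, {\em Proc. London Math. Soc.} (3) {\bf 7} (1957).

\bibitem{DKM} Z. Dvo\v r\'ak, R. J. Kang, and D. Mik\v san\'ik, On Borodin--Kostochka conjecture for correspondence coloring, arXiv:2603.14427.

\bibitem{DP} Z. Dvo\v r\'ak and L. Postle, Correspondence coloring and its application to list-coloring planar graphs without cycles of lengths 4 to 8, {\em J. Combin. Theory Ser. B} {\bf 129} (2018).

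\bibitem{Gallai} T. Gallai, Kritische Graphen I, II, {\em Publ. Math. Inst. Hungar. Acad. Sci.} {\bf 8} (1963).

\bibitem{Haxell} P. E. Haxell, A note on vertex list colouring, {\em Combin. Probab. Comput.} {\bf 10} (2001).

\bibitem{KP20} T. Kelly and L. Postle, A local epsilon version of Reed's conjecture, {\em J. Combin. Theory Ser. B} {\bf 141} (2020).

\bibitem{KP23} T. Kelly and L. Postle, On the density of critical graphs with no large cliques, {\em Combinatorica} {\bf 43} (2023).

\bibitem{KR} H. A. Kierstead and L. Rabern, Improved lower bounds on the number of edges in list critical and online list critical graphs, {\em J. Combin. Theory Ser. B} {\bf 140} (2020).

\bibitem{KSS} A. V. Kostochka, T. Schweser, and M. Stiebitz, Generalized DP-colorings of graphs, arXiv:1908.00282.

\bibitem{KS99} A. V. Kostochka and M. Stiebitz, Excess in colour-critical graphs, {\em Bolyai Soc. Math. Stud.} {\bf 7} (1999).

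\bibitem{KS03} A. V. Kostochka and M. Stiebitz, A new lower bound on the number of edges in colour-critical graphs and hypergraphs, {\em J. Combin. Theory Ser. B} {\bf 87} (2003).

\bibitem{KY14} A. Kostochka and M. Yancey, Ore's conjecture on color-critical graphs is almost true, {\em J. Combin. Theory Ser. B} {\bf 109} (2014).

\bibitem{KY18} A. Kostochka and M. Yancey, A Brooks-type result for sparse critical graphs, {\em Combinatorica} {\bf 38} (2018).

\bibitem{Rabern} L. Rabern, A better lower bound on average degree of $k$-list-critical graphs, arXiv:1608.06989.

\bibitem{Reed} B. Reed, A strengthening of Brooks' theorem, {\em J. Combin. Theory Ser. B} {\bf 76} (1999).

\end{thebibliography}

\end{document}
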